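\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$\medskip}

\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\gw}{\mathsf{gw}}
\newcommand{\emb}{\mathsf{em}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
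\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mbar}{\overline M}

\title{Integral counts of embedded curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{Parker}, Parker asked for integer invariants which count embedded holomorphic curves and discard all maps that factor through simpler curves. This paper constructs such invariants for every smooth projective variety, in every dimension and genus, from a virtual class on the locus of abstractly smoothable curves in the Hilbert scheme. For every projective threefold, these integers determine the primary Gromov--Witten invariants by a universal formula, and they equal the Gopakumar--Vafa invariants in Fano classes and in primitive classes. For semipositive varieties of any dimension $n\geq3$, they equal the genus zero Gopakumar--Vafa invariants.
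\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A curve in a variety $X$ is the image of many stable maps, since it can be covered several times and constant components can be attached. Gromov--Witten invariants count all these maps, with rational weights. Following a proposal of Fukaya and Ono \cite{FO}, Parker \cite{Parker} obtained integers by discarding the maps with automorphisms. In Section 6.2 of that paper he asks for more: an integer invariant which discards every map that factors through a simpler curve, and so is a count of embedded curves. We shall construct such an invariant for all smooth projective varieties.

Call a proper one dimensional scheme $Y$ \emph{smoothable} if it is a flat limit of smooth connected curves. The smoothing is abstract, so for $Y\subset X$ it need not take place inside $X$. For a curve class $\beta\neq0$, let
\[\Emb_g(X,\beta)\subset\Hilb(X)\]
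be the scheme of smoothable subschemes of class $\beta$ with $\chi(\cO_Y)=1-g$. Write $n=\dim X$, and
\[v(g,c):=(n-3)(1-g)+c .\]

\begin{thm}\label{construction}
Let $X$ be a smooth projective variety over a field, and let $c=c_1(X)\cdot\beta$. The projective scheme $\Emb_g(X,\beta)$ carries a canonical class
\[[\Emb_g(X,\beta)]^{\vir}\in A_{v(g,c)}(\Emb_g(X,\beta))\]
with integer coefficients. This class is invariant under smooth projective deformations of $X$. On the open set of embedded nodal curves, it is the virtual class of Gromov--Witten theory.
\end{thm}

From now on the field is $\mathbb C$. Pull this class back to the $k$-fold fiber product of the universal curve and push it forward to $X^k$. Pairing with $\gamma_1,\dotsc,\gamma_k\in H^*(X,\mathbb Z)$ gives integers
\[E_{g,\beta}(\gamma_1,\dotsc,\gamma_k).\]
They vanish for large $g$, because the Hilbert scheme is then empty.

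We shall compare these integers with Gromov--Witten invariants on the Chow variety $Z$ of effective $1$-cycles of class $\beta$. Let
\[\gw_{g,\beta},\ \emb_{g,\beta}\in H_{2v(g,c)}(Z,\mathbb Q)\]
be the images of the virtual classes of $\Mbar_g(X,\beta)$ and $\Emb_g(X,\beta)$. Integration over the universal cycle turns $\gamma\in H^*(X)$ into $\mu(\gamma)\in H^{*-2}(Z)$. Pairing $\gw_{g,\beta}$ or $\emb_{g,\beta}$ with $\mu(\gamma_1)\dotsm\mu(\gamma_k)$ gives the primary Gromov--Witten invariant or $E_{g,\beta}(\gamma_1,\dotsc,\gamma_k)$ respectively. Write $m_*$ for the map on homology induced by multiplying cycles by $m$. Under this multiplication, $\mu(\gamma)$ pulls back to $m\mu(\gamma)$.

The construction also gives a space $\Emb_{\fT}(X)$ and a virtual class for other stacks $\fT$ of abstract curves. The next theorem says that what we discard comes from simpler curves. Let $Z^{\mathrm{fac}}\subset Z$ be the set of cycles of genus $g$ stable maps which cover some curve more than once, or contract a subcurve of positive arithmetic genus.

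\begin{thm}\label{decomposition}
If $n\geq3$, there is a finite decomposition
\[\gw_{g,\beta}=\emb_{g,\beta}+\sum_{\fT}q_*\bigl(\alpha_{\fT}\cap[\Emb_{\fT}(X)]^{\vir}\bigr)\]
in which the terms have the following form.
\begin{itemize}
\item $\fT$ is a smooth stack of curves $Y$ with subcurves $Y_1,\dotsc,Y_k$, and $q$ is the cycle map $\sum m_i[Y_i]$ for some integers $m_i>0$.
\item The general $Y$ is connected and reduced, with irreducible components $Y_i$. Either some $m_i>1$, or the geometric genera of the $Y_i$ add up to less than $g$.
\item $\alpha_{\fT}$ is a rational cohomology class with compact support in $q^{-1}(Z^{\mathrm{fac}})$.
\end{itemize}
\end{thm}

For threefolds, the discarded terms are given by a universal formula. No positivity of $c_1(X)$ is assumed.

\begin{thm}\label{threefolds}
There are series $A_{h,m}(u)\in\mathbb Q((u))$ so that the following holds for every smooth projective threefold. If $c=c_1(X)\cdot\beta>0$, then
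\begin{equation}\label{fano}
\sum_g\gw_{g,\beta}\,u^{2g-2}=\sum_h\emb_{h,\beta}\,u^{2h-2}\left(\frac{\sin(u/2)}{u/2}\right)^{2h-2+c}.
\end{equation}
If $c=0$, then
\begin{equation}\label{cy}
\sum_g\gw_{g,\beta}\,u^{2g-2}=\sum_{m\beta'=\beta}\ \sum_h m_*\emb_{h,\beta'}\,A_{h,m}(u).
\end{equation}
Writing $s=2\sin(u/2)$, we have
\[A_{h,1}=s^{2h-2},\qquad A_{0,m}=\frac1m\Bigl(2\sin\frac{mu}2\Bigr)^{-2},\qquad A_{1,m}=\sum_{i\mid m}\frac im,\qquad A_{2,2}=\frac{15}2s^4,\]
and $A_{h,m}=O(u^{2m(h-1)})$ for $h\geq1$.
\end{thm}

These formulas are triangular, so the integers $E_{g,\beta}$ and the primary Gromov--Witten invariants of a threefold determine each other. In particular, $E_{g,\beta}$ is then a symplectic invariant. Equation (\ref{fano}) is the equation by which Pandharipande \cite{Pand} defines Gopakumar--Vafa invariants. Therefore $E_{g,\beta}$ \emph{is} the Gopakumar--Vafa invariant when $c>0$. By (\ref{cy}), the same is true when $c=0$ and either $\beta$ is primitive or $g=0$.

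In genus zero there is no restriction on the dimension. Call $X$ \emph{semipositive} if no genus zero stable map to $X$ has Chern number in the interval $[3-n,0)$. Fano and Calabi--Yau manifolds are semipositive.

\begin{thm}\label{genus zero}
Let $X$ be semipositive, with $n\geq3$. Then
\[\gw_{0,\beta}=\emb_{0,\beta}\ \text{ if }c>0,\qquad\qquad \gw_{0,\beta}=\sum_{m\beta'=\beta}\frac1{m^3}\,m_*\emb_{0,\beta'}\ \text{ if }c=0 .\]
\end{thm}

So the genus zero invariants that Klemm and Pandharipande \cite{KP} define for Calabi--Yau $n$-folds are the integers $E_{0,\beta}(\gamma_1,\dotsc,\gamma_k)$. Pandharipande and Zinger \cite{PZ} had hoped for a sheaf theoretic approach to curve counting in these dimensions.

\begin{cor}\label{algebraic}
Let $X$ be semipositive, with $n\geq3$. For $k\geq3$, the image of $[\Mbar_{0,k}(X,\beta)]^{\vir}$ in $H_*(X^k,\mathbb Q)$ is the class of an algebraic cycle with integer coefficients. In particular, the small quantum product preserves the lattice of classes of such cycles.
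\end{cor}

This class was known to be integral, by symplectic methods, and to be a rational multiple of an algebraic class. The corollary does not follow from those two facts, because the integral Hodge conjecture is false in general.

\subsection{Outline of the construction and proofs}

The usual obstruction theory of the Hilbert scheme does not give a virtual class; see \cite{PT}. However, a subscheme is an abstract curve $Y$ together with a map to $X$. Deformations of the map are governed by $H^0(Y,T_X)$ and $H^1(Y,T_X)$, however bad $Y$ is. So $\Hilb(X)$ has a perfect obstruction theory relative to the stack of all curves. That stack has no useful fundamental class, but its smoothable component does. Pulling that class back proves Theorem \ref{construction}. The coefficients are integers because the Hilbert scheme is a scheme.

The comparison theorems take more work. We construct one holomorphic family $\cX\to B$, over a smooth base, whose fibers are deformations of neighborhoods of the cycles in $Z$. Its space of cycles $\cZ$ contains $Z$ as the zero set of a continuous map. Virtual classes for $X$ are recovered by capping with the Thom class $\kappa$ of this map.

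The family is large enough to remove all obstructions to deforming embeddings, including embeddings of nonreduced curves. So the smoothable locus becomes the closure of the set of smooth embedded curves, and
\begin{equation}\label{closure}
\emb_{g,\beta}=\kappa\cap\Bigl[\,\overline{\{\text{smooth connected genus $g$ curves in fibers of }\cX\}}\,\Bigr].
\end{equation}
This is the sense in which $E_{g,\beta}$ counts embedded curves and nothing else.

The Gromov--Witten class of $\cX\to B$ is a sum of pieces supported on irreducible subsets of $\cZ$. If the general cycle in such a subset has a component of negative expected dimension, $\kappa$ kills the piece. In the situations of Theorems \ref{threefolds} and \ref{genus zero}, a dimension count leaves only multiples of smooth curves, and we show that their coefficients are universal.

\subsection{Example: how covers of a rigid curve are discarded}\label{example}

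Let $C\subset X$ be a smooth rational curve with normal bundle $N=\cO^{n-3}\oplus\cO(-1)^2$, and let $Y$ be a subscheme supported on $C$ with cycle $mC$. Filter $\cO_Y$ by powers of the ideal of $C$. Each graded piece is a quotient of some $\Sym^jN^\vee$, so it is globally generated on $\mathbb P^1$, and its Euler characteristic is at least its rank. Therefore
\[\chi(\cO_Y)\geq m .\]
A point of $\Emb_g$ has $\chi(\cO_Y)=1-g\leq1$. This forces $m=1$, $g=0$ and $Y=C$. So $C$ appears once, and it does not appear in higher degree or higher genus. By contrast, a double line in a plane is smoothable, and is kept as a limit of conics.

\subsection{Comparison to earlier curve counts}

Parker's integer invariants were developed further by Bai and Xu \cite{BX}. Constant components are removed by the reduced invariants of Zinger, which were extended to all genera in \cite{CMMP} and \cite{Xu}. These theories all retain contributions from multiple covers.

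For threefolds, integrality of Gopakumar--Vafa invariants is due to Zinger \cite{Zinger} in Fano classes and to Ionel and Parker \cite{IP} in Calabi--Yau classes. The latter paper also proves genus zero integrality for semipositive manifolds. Our point is to identify such integers with integrals over a fixed projective scheme. Nesterov \cite{Nesterov} identifies the invariants of Fano and primitive classes of threefolds with integrals over a stack of unramified maps. Katz \cite{Katz} and Maulik and Toda \cite{MT} give definitions for Calabi--Yau threefolds using sheaves. Clemens and Kley \cite{CK} define virtual counts on Hilbert schemes under unobstructedness hypotheses.

Our proofs owe most to Pardon \cite{Pardon}. Regluing along a divisor, letting the perturbation depend on the cycle, and the dimension count are his ideas. Karpov and Thimm \cite{KT} adapt them to Calabi--Yau fourfolds. Pardon patches local deformations over simplicial bases, and his generation theorem assumes $-K_X$ nef. The new ingredients here are a single family over a smooth base, the identity (\ref{closure}), and the vanishing in Lemma \ref{vanishing}.

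Parker suggested that a count of embedded curves in a Calabi--Yau threefold should equal the number $e_{\beta,g}$ of elementary curves defined in \cite{IP}. Those numbers are defined by the numerical form of (\ref{cy}), with $A_{h,m}$ replaced by the coefficient of $q^m$ in
\[\log\sum_{\lambda}q^{|\lambda|}\prod_{\square\in\lambda}\Bigl(2\sin\frac{\mathrm{hook}(\square)\,u}2\Bigr)^{2h-2},\]
where $\lambda$ runs over partitions. This coefficient equals $A_{h,m}$ if $h\leq1$ or $m=1$. It is $\frac{15}2s^4-2s^6$ if $h=m=2$, and it is $O(u^{2m(h-1)})$ for $h\geq1$. Theorem \ref{threefolds} therefore gives $e_{\beta,g}=E_{g,\beta}$ when $\beta$ is primitive or $g\leq3$. In genus four a correction appears. If $H_2(X,\mathbb Z)$ is torsion free and $\beta$ is primitive, then
\[e_{2\beta,4}=E_{4,2\beta}+2E_{2,\beta}.\]

\section{Virtual classes on Hilbert schemes of curves}

By a curve we mean a proper scheme of dimension at most one. Flat proper families of curves form an algebraic stack $\fM$, locally of finite type \cite[Tag 0D5A]{Stacks}. The universal subscheme defines a map from the Hilbert scheme of curves $\Hilb(X)$ to $\fM$.

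\begin{defn}
Let $\fS_g\subset\fM$ be the closure, with its reduced structure, of the open substack of smooth geometrically connected curves of genus $g$. It is integral, of dimension $3g-3$.

Given a stack $\fT$ of pure dimension and a representable, separated map $\fT\to\fM$ locally of finite type, define
\[\Emb_{\fT}(X):=\Hilb(X)\times_{\fM}\fT .\]
Define $\Emb_g(X,\beta)$ to be the part of $\Emb_{\fS_g}(X)$ where the curve has class $\beta$.
\end{defn}

Let $\pi:\cY\to\Emb_{\fT}(X)$ be the universal curve and $f:\cY\to X$ the universal map.

\begin{lemma}\label{obstruction}
$(R\pi_*f^*T_X)^\vee$ is a perfect obstruction theory for $\Emb_{\fT}(X)\to\fT$.
\end{lemma}

\pf
The map $\pi$ is flat and proper with fibers of dimension at most one. So $R\pi_*f^*T_X$ is perfect of amplitude $[0,1]$ and commutes with base change. For any complex $G$, the projection formula gives
\[\operatorname{Hom}\bigl((R\pi_*f^*T_X)^\vee,G\bigr)=\operatorname{Hom}(f^*\Omega_X,\pi^*G).\]
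Let $L$ be the cotangent complex of $\Emb_{\fT}(X)$ over $\fT$. By flatness, $\pi^*L$ is the cotangent complex of $\cY$ over the universal curve of $\fT$. The differential of $f$ therefore defines a map $(R\pi_*f^*T_X)^\vee\to L$.

Let $S$ be an affine scheme mapping to $\Emb_{\fT}(X)$, and let $S\subset S'$ be a square zero extension over $\fT$, with ideal $I$. The curve $\cY_S$ then comes with a flat extension over $S'$. As $X$ is smooth, the obstruction to extending $f$ lies in $H^1(\cY_S,f^*T_X\otimes\pi^*I)$. When it vanishes, the extensions form a torsor under $H^0$. Any extension of a closed embedding is a closed embedding. This is the criterion of \cite[Theorem 4.5]{BF}.
\stop

The virtual pullback of \cite{Manolache}, applied to $[\fT]$, now gives a class $[\Emb_{\fT}(X)]^{\vir}$ with integer coefficients. By Riemann--Roch, its dimension at $Y$ is
\[\dim\fT+\chi(Y,T_X)=\dim\fT+c_1(X)\cdot[Y]+n\chi(\cO_Y).\]

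\medskip

\noindent\emph{Proof of Theorem \ref{construction}:}
$\Emb_g(X,\beta)$ is a closed subscheme of a Hilbert scheme with fixed Hilbert polynomial, so it is projective. Taking $\fT=\fS_g$ gives a class of dimension $3g-3+c+n(1-g)=v(g,c)$.

For a smooth projective family over a smooth base $B$, the proof of Lemma \ref{obstruction} gives an obstruction theory relative to $\fS_g\times B$. Virtual pullbacks commute with Gysin maps \cite[Section 4]{Manolache}, so the resulting class restricts to the virtual class of each fiber. This is deformation invariance.

Connected nodal curves of genus $g$ form a smooth open substack of $\fM$ contained in $\fS_g$. Over it, our obstruction theory is the one used for stable maps.
\stop

The next lemma uses the fact that restricting a map to a \emph{subcurve} again has a two term obstruction theory.

\begin{lemma}\label{vanishing}
Suppose that $\fT$ is smooth, and that its universal curve $Y$ has a closed subscheme $Y_1$ which is flat over $\fT$. Suppose that the map $\fT\to\fM$ defined by $Y_1$ factors through a smooth stack $\fS$ of pure dimension which is representable over $\fM$. Then $[\Emb_{\fT}(X)]^{\vir}$ vanishes in rational Borel--Moore homology on the open and closed subset where
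\[\dim\fS+\chi(Y_1,T_X)<0 .\]
\end{lemma}

\pf
We use the following results of \cite[Section 3]{Khan}. A quasi-smooth map of derived Artin stacks $A\to A'$, of virtual dimension $r$, has a class $[A/A']\in H^{\BM}_{2r}(A/A')$. These classes are compatible with composition and base change, and they recover the usual virtual classes.

Fix the value $\chi$ of $\chi(Y_1,T_X)$. Let $A$ and $A_1$ be the derived stacks of embeddings into $X$ of $Y$ and $Y_1$ respectively, over $\fT$. Let $A_0$ be the derived stack of embeddings of $Y_1$ over $\fS$. Then $A_1=A_0\times_{\fS}\fT$.

Restriction gives a map $A\to A_1$, with relative tangent complex $R\Gamma(Y,I_{Y_1}\otimes T_X)$. The ideal $I_{Y_1}\subset\cO_Y$ is flat over $\fT$, so this complex is perfect of amplitude $[0,1]$. Hence $A\to A_1$ is quasi-smooth, and
\[[A]^{\vir}=[A/A_1]\circ[A_1/\fT]\circ[\fT].\]
The class $[A_1/\fT]$ is the base change of $[A_0/\fS]$. As $\fS$ is smooth, the latter class lies in
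\[H^{\BM}_{2\chi}(A_0/\fS)\cong H^{\BM}_{2(\chi+\dim\fS)}(A_0).\]
This group is zero, because its degree is negative and the classical truncation of $A_0$ is an algebraic space.
\stop

\section{Regular families}

\subsection{Moduli spaces in a family}

By a \emph{family} we mean a holomorphic submersion $\cX\to B$ of complex manifolds, with fibers $X_t$ of dimension $n\geq3$ which need not be compact. Let $b=\dim B$, and let $T$ be the vertical tangent bundle. The Chern number of a cycle is the degree of $T$ on it. Homology has rational coefficients.

We use the Barlet space \cite{Barlet} of nonzero compact effective $1$-cycles in the fibers, and the relative Douady space $\cD$ of curves in the fibers \cite{Pourcin}. Families of compact analytic curves are locally projective, so $\cD$ maps to the analytification of $\fM$.

We always work over an open neighborhood $\cZ$ of a given compact set of cycles, and we shrink $\cZ$ without comment. There will always be a divisor $D\subset\cX$ which meets each component of each $z\in\cZ$ in a nonempty finite set. The Chern number and the degree $d:=D\cdot z$ will be constant on $\cZ$. In particular, all multiplicities are at most $d$.

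As in \cite{Pardon}, we need the analytic versions of some standard constructions. We list them with the reasons that they carry over.

\medskip

\noindent(A1) \emph{Stable maps.} Connected genus $g$ stable maps with cycle in $\cZ$ form an analytic Deligne--Mumford stack $\cM_g$. Its charts are Douady spaces of graphs over versal families of nodal curves. The cycle map $p:\cM_g\to\cZ$ is holomorphic on the underlying reduced space. It is proper by Gromov compactness.

\medskip

\noindent(A2) \emph{Flattening.} A subspace of $\cX\times_BV$ which is proper over a reduced space $V$ has flat strict transform over some proper modification of $V$ \cite{Hironaka}. Let $V\subset\cZ$ be an irreducible analytic subset. On a dense Zariski open subset of $V$, the number, multiplicities, geometric genera and Chern numbers of the components of the cycle are constant. We call these cycles \emph{general}. After a proper generically finite cover of $V$, the support of the general cycle and each of its components extend to flat families.

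\medskip

\noindent(A3) \emph{Virtual classes.} Both $\cM_g$ and $\cD\times_{\fM}\fT$ have the obstruction theory $R\pi_*f^*T$ of Lemma \ref{obstruction}, relative to the product of $B$ with the stack of domains. Near a compact set, it has a global resolution. Indeed, $\omega\otimes f^*\cO(3D)$ or $\cO(D)$ is relatively ample. So $f^*T$ is a subbundle of a bundle $G$ with $R^1\pi_*G=0$, and we may use $\pi_*G\to\pi_*(G/f^*T)$.

The construction of \cite{BF} is local, and gives an analytic cone of pure dimension in the bundle $\pi_*(G/f^*T)$. The virtual class in Borel--Moore homology is the cap product of this cone with the Thom class. It restricts to open subsets, and for algebraic families it is the class of the algebraic virtual cycle. It is compatible with Gysin restriction to submanifolds of $B$, since Vistoli's rational equivalence is also a canonical local construction \cite{Kresch}.

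\medskip

\noindent(A4) \emph{Decomposition.} Let $C_i$ be the irreducible components of the cone for $\cM_g$, and let $V_i\subset\cZ$ be their images. Each $V_i$ is an irreducible analytic subset, and there is a locally finite sum
\[p_*[\cM_g]^{\vir}=\sum_i\xi_i,\qquad \xi_i\in H^{\BM}_*(V_i).\]
Moreover, $\xi_i$ lifts to $H^{\BM}_*(V')$ for every proper, generically finite surjection $V'\to V_i$. To see this, choose a component of $C_i\times_{V_i}V'$ which dominates $C_i$. Its class pushes forward to a positive multiple of $[C_i]$. Cap it with the Thom class and push it to $V'$.

\subsection{Regularity}

\begin{defn}
A map $f:Y\to X_t$ from a curve is \emph{regular} if the Kodaira--Spencer map
\[T_tB\longrightarrow H^1(Y,f^*T)\]
is surjective. A subspace is regular if its inclusion is. A cycle $z$ is regular if every curve $Y\subset X_t$ with $[Y]\leq z$ is regular.
\end{defn}

On a curve, $H^1$ is right exact and ignores sheaves of finite length. This has two consequences. If $Y$ is regular and $Y'\subset Y$ away from finitely many points, then $Y'$ is regular. If $Y$ is regular and $\nu:Y'\to Y$ has $R^1\nu_*\cO=0$ and $\nu_*\cO/\cO_Y$ of finite length, then the map $Y'\to X_t$ is regular.

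\begin{lemma}\label{smoothness}
Let $\fT$ be a stack with a flat family of curves. Near a regular map $f:Y\to X_t$, the space of maps from these curves to fibers of $\cX$ is smooth over $\fT$, of relative dimension $b+\chi(Y,f^*T)$. Its virtual class there is its fundamental class.
\end{lemma}

\pf
Let $S$ be a smooth chart for $\fT$. Locally, the space of maps is the zero set in $S\times B\times H^0(Y,f^*T)$ of a holomorphic map to $H^1(Y,f^*T)$. The derivative of this map in the $B$ directions is the Kodaira--Spencer map, which is surjective. The implicit function theorem gives smoothness over $S$. The equations then form a regular sequence, so the cone is the whole obstruction bundle.
\stop

For $j\geq1$, let $\cE_{h,j}\subset\cD\times_{\fM}\fS_h$ be the open set where $j[Y]\in\cZ$. Write $p(Y)=j[Y]$ for its cycle map.

\begin{lemma}\label{dense}
Suppose that every cycle in $\cZ$ is regular, with Chern number $c$. Then $\cE_{h,j}$ is reduced, of pure dimension $b+v(h,c/j)$, and its virtual class is its fundamental class. The smooth curves are smooth points of $\cE_{h,j}$, and they are dense. The map $p:\cE_{h,j}\to\cZ$ is proper.
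\end{lemma}

\pf
Everything except properness follows from Lemma \ref{smoothness} and the definition of $\fS_h$. Multiplication of cycles by $j$ is proper, so we may assume $j=1$.

The cycles which are smooth curves of multiplicity one form the complement of an analytic subset of $\cZ$. Connectedness and genus are locally constant on this complement. So the closure $V$ of the set of smooth connected genus $h$ curves is a union of irreducible components of $\cZ$. By (A2), some proper modification $V'$ of $V$ maps to $\cE_{h,1}$ over $\cZ$. This map is proper and has dense image, so it is surjective. Hence $\cE_{h,1}$ is proper over $\cZ$. (Compare \cite{Fujiki}.)
\stop

We shall check regularity on a thickening whose order does not depend on the family. Let $I_z$ be the ideal of the reduced support of $z$.

\begin{lemma}\label{open}
If the subspace $V(I_z^{nd^2})$ is regular, then every cycle near $z$ is regular.
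\end{lemma}

\pf
Let $\cI$ be the ideal of the reduced support of the universal cycle in $\cX\times_B\cZ$. Let $\Gamma=V(\cI^d)$, with its proper projection $\pi$ to $\cZ$. The sheaf $R^1\pi_*(T|_\Gamma)$ is coherent. It commutes with base change, because the fibers are one dimensional. The Kodaira--Spencer map is a map to it from the pullback of $TB$. By Nakayama's lemma, regularity of the fiber $\Gamma_{z'}$ is an open condition on $z'$.

We claim that $\Gamma_z$ is regular. At a general point of a component of $z$ with multiplicity $m\leq d$, choose coordinates $(x,y_1,\dotsc,y_{n-1})$ in which the component is $\{y=0\}$. Nearby cycles are $m$-sheeted branched covers of the $x$-disc. By the definition of the Barlet space, each $y_i$ satisfies on them a monic equation of degree $m$, with coefficients holomorphic in $x$ and the cycle. This equation lies in $\cI$ and restricts to $y_i^m$ over $z$. So $y_i^{md}$ vanishes on $\Gamma_z$. Hence $\Gamma_z\subset V(I_z^{nd^2})$ away from finitely many points, which proves the claim.

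It follows that $\Gamma_{z'}$ is regular for $z'$ near $z$. This fiber contains $V(I_{z'}^d)$. The multiplicities of $z'$ are at most $d$, so any $Y$ with $[Y]\leq z'$ lies in $V(I_{z'}^d)$ away from finitely many points. Therefore $Y$ is regular.
\stop

\subsection{Dimension counts}

\begin{lemma}\label{dimension}
Consider the cycles whose support is connected and regular, and has $k$ irreducible components, of geometric genera $h_i$ and Chern numbers $c_i$. They are covered by countably many holomorphic images of manifolds of dimension at most
\[b+(n-3)\Bigl(1-\sum h_i\Bigr)+\sum c_i-(k-1).\]
For those with $k=1$ and singular support, the bound may be lowered by $n-2$.
\end{lemma}

\pf
Let $Y$ be the support. Form a connected curve $Y'$ from the normalization of $Y$ by making $k-1$ identifications of pairs of points which have the same image in $Y$. The map $Y'\to X_t$ is regular and has no automorphisms. For each pattern of identifications, the curves $Y'$ form a flat family over a smooth stack of dimension at most $\sum(3h_i-3)+2(k-1)$. Also $\chi(\cO_{Y'})=\sum(1-h_i)-(k-1)$. By Lemma \ref{smoothness}, these maps form a manifold of dimension at most
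\[b+\sum(3h_i-3)+2(k-1)+\sum c_i+n\sum(1-h_i)-n(k-1).\]
This is the stated bound.

If $Y$ is irreducible and singular, its normalization factors through a curve $Y'$ with one node or one cusp. This adds at most $2$ to the dimension of the stack of domains, and lowers $\chi(Y',T)$ by $n$.
\stop

\begin{cor}\label{top}
Suppose that $n=3$ or $g=0$, and that every cycle in $\cZ$ is regular, with Chern number $c$. Let $V\subset p(\cM_g)$ be an irreducible analytic subset whose general cycle has no component of negative Chern number. Then $\dim V\leq b+v(g,c)$. If equality holds, then $V=p(W)$ for an irreducible component $W$ of some $\cE_{h,j}$ with $h\leq g$ and $(j-1)c=0$.
\end{cor}

\pf
Write the general cycle as $\sum m_iY_i$. If $g=0$, then all $h_i=0$. So in both cases the bound in Lemma \ref{dimension} is
\[b+v(g,c)-\sum(m_i-1)c_i-(k-1).\]
Equality forces $k=1$, $(m_1-1)c_1=0$, and $Y_1$ smooth. Then $V$ lies in $p(\cE_{h_1,m_1})$, which has the same dimension by Lemma \ref{dense}.
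\stop

\section{A regular thickening of the Chow variety}

\subsection{Regluing}

The following construction is a form of the one in \cite{Pardon}. Let $D$ be a divisor which meets a curve $Y$ in finitely many points. A meromorphic vector field $w$, defined near $Y\cap D$ with poles along $D$, has a polar part. This determines a class $\delta(w)\in H^1(Y,T)$. If $H^1(Y,T(\ell D))=0$, then the map
\begin{equation}\label{polar}
\delta:H^0\bigl(Y\cap\ell D,\,T(\ell D)\bigr)\longrightarrow H^1(Y,T)
\end{equation}
is surjective. Indeed, $T|_Y\to T(\ell D)|_Y$ has kernel of finite length, and its cokernel is $T(\ell D)|_{Y\cap\ell D}$.

\begin{lemma}\label{reglue}
Let $\cX_0\to B_0$ be a family, $K\subset\cX_0$ a compact set, and $D$ a divisor defined near $K$. Let $w_1,\dotsc,w_r$ be vertical meromorphic vector fields defined near $K\cap D$, with poles along $D$. There is a family $\cX\to B_0\times\Delta$, where $\Delta\subset\mathbb C^r$ is a ball with coordinates $e_i$, so that
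\begin{itemize}
\item the restriction to $e=0$ is an open neighborhood $U$ of $K$ in $\cX_0$, and $D$ extends to a divisor in $\cX$;
\item on any curve in a fiber which is supported in $K$ and meets $D$ in finitely many points, the Kodaira--Spencer class of $\partial/\partial e_i$ is $\pm\delta(w_i)$.
\end{itemize}
\end{lemma}

\pf
Let $\rho$ be the norm of the canonical section of $\cO(D)$ in some Hermitian metric. Choose $\epsilon>0$ and a relatively compact neighborhood $U$ of $K$ so that the $w_i$ are defined near $\overline U\cap\{\rho\leq5\epsilon\}$. Let $\psi$ be a smooth function of $\rho$ which is $1$ for $\rho\leq3\epsilon$ and $0$ for $\rho\geq4\epsilon$.

For small $e$, let $\phi_e$ be the time one flow of $\psi\sum e_iw_i$ on $U\cap\{\rho>\epsilon\}$. The map $\Phi(x,e)=(\phi_e(x),e)$ is a diffeomorphism onto an open subset of $\cX_0\times\Delta$, and it preserves the projection to $B_0\times\Delta$. After shrinking $\Delta$, it is holomorphic where $\epsilon<\rho<2\epsilon$.

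Let $\cX=U\times\Delta$. Use the product complex structure on $\{\rho<2\epsilon\}$, and the pullback of the product structure under $\Phi$ on $\{\rho>\epsilon\}$. These agree on the overlap. At $e=0$, the two resulting holomorphic lifts of $\partial/\partial e_i$ differ on the overlap by $\pm w_i$. This \v Cech cocycle represents $\pm\delta(w_i)$.
\stop

\subsection{The global family}

Return to the projective manifold $X$, and embed its Chow variety $Z$ in some $\mathbb P^N$. To choose vector fields for all cycles at once, we use Jouanolou's device of replacing $\mathbb P^N$ by the smooth affine variety
\[J:=\{(\zeta,\eta)\in\mathbb P^N\times(\mathbb P^N)^*:\eta(\zeta)\neq0\}.\]
The projection $J\to\mathbb P^N$ has the continuous section $\sigma(\zeta)=(\zeta,\bar\zeta)$.

\begin{prop}\label{thickening}
There is a family $\cX\to B=J\times\Delta$ and an open set $\cZ$ of its cycles so that
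\begin{enumerate}
\item the restriction of $\cX$ to $e=0$ is an open subset of $X\times J$;
\item $\cZ\cap\{e=0\}$ is an open neighborhood in $Z\times J$ of the graph of $\sigma|_Z$;
\item every cycle in $\cZ$ is regular.
\end{enumerate}
\end{prop}

\pf
Containing a given curve imposes at least $a+1$ linear conditions on sections of $\cO_X(a)$. So for $a\geq\dim Z$, a general hypersurface $D$ of degree $a$ contains no component of any cycle in $Z$. Let $d=D\cdot\beta$.

Let $\cI$ be the ideal of the closed subvariety
\[\{(x,(\zeta,\eta)):\zeta\in Z\text{ and $x$ is in the support of }\zeta\}\subset X\times J,\]
and let $\Theta=V(\cI^{nd^2})$. This scheme is projective over $J$, with fibers $\Theta_t$ of dimension at most one. By Serre vanishing and base change, there is an $\ell$ with $H^1(\Theta_t,T_X(\ell D))=0$ for all $t\in J$.

The scheme $\Theta\cap(\ell D\times J)$ is finite over $J$, so it is affine. The sections of $T_X(\ell D)$ over it are generated, as a module over the coordinate ring of $J$, by finitely many sections $w_1,\dotsc,w_r$. By Siu's theorem \cite{Siu}, a Stein subvariety of a complex manifold has a Stein open neighborhood. By Cartan's Theorem B, the $w_i$ extend to sections of $T_X(\ell D)$ on such a neighborhood in $X\times J$. By (\ref{polar}), the classes $\delta(w_i)$ span $H^1(\Theta_t,T_X)$ for every $t$.

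Apply Lemma \ref{reglue} to $X\times J\to J$ and the compact set
\[K=\{(x,\sigma(z)):z\in Z\text{ and $x$ is in the support of }z\}.\]
For each $z\in Z$, the fiber $\Theta_{\sigma(z)}$ is regular in the new family, and it contains $V(I_z^{nd^2})$. By Lemma \ref{open}, every cycle in a neighborhood of the graph of $\sigma|_Z$ is regular.
\stop

Identify $Z$ with this graph, and write $(t,e):\cZ\to J\times\Delta$ for the projection. The map $(z,t)\mapsto\sigma(z)$ is defined on the closed subset $\cZ\cap\{e=0\}$. As $J$ is a manifold, this map extends to a continuous map $\tilde\sigma:\cZ\to J$ after shrinking $\cZ$. Then $Z$ is the set where $e=0$ and $t=\tilde\sigma$.

\begin{defn}
Define $\kappa\in H^{2b}(\cZ,\cZ\setminus Z)$ to be the product of the pullback under $e$ of the Thom class of $0\in\Delta$ and the pullback under $(t,\tilde\sigma)$ of the Thom class of the diagonal in $J\times J$.
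\end{defn}

Capping with $\kappa$ sends $H_*^{\BM}(\cZ)$ to $H_{*-2b}(Z)$.

\begin{lemma}\label{restriction}
Let $\cN$ be $\cM_g$ or an open subset of $\cD\times_{\fM}\fT$. Let $q:\cN\to\cZ$ be the cycle of the stable map, or a positive combination of the cycles of flat subcurves defined over $\fT$. Then $q^{-1}(Z)$ is an open subset of the corresponding moduli space $N$ for $X$, and on this subset
\[q^*\kappa\cap[\cN]^{\vir}=[N]^{\vir}.\]
In particular,
\[\kappa\cap p_*[\cM_g]^{\vir}=\gw_{g,\beta},\qquad\qquad \kappa\cap p_*[\cE_{h,j}]=\sum_{j\beta'=\beta}j_*\emb_{h,\beta'} .\]
\end{lemma}

\pf
The subspace $\{e=0\}$ of $\cN$ is open in $N\times J$. By (A3), capping with the first factor of $\kappa$ gives the restriction of $[N]^{\vir}\times[J]$. There the second factor is the Thom class of the graph of a continuous map to $J$, and capping with it gives $[N]^{\vir}$.

A stable map or a smoothable curve is connected, so its image is the support of its cycle. Therefore $q^{-1}(Z)$ is the whole moduli space for $X$ in these two cases. For $\cE_{h,j}$ we also use Lemma \ref{dense}.
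\stop

The case $j=1$ is equation (\ref{closure}).

\subsection{Classes supported on a subvariety}

\begin{prop}\label{represent}
Let $V\subset\cZ$ be an irreducible analytic subset whose general cycle $\sum m_iY_i$ is connected. There is a proper generically finite surjection $V'\to V$ and a smooth stack $\fT$ of curves with subcurves so that the following holds.
\begin{enumerate}
\item The general member of $\fT$ is a connected reduced curve whose irreducible components are the given subcurves. They have the same geometric genera as the $Y_i$.
\item For every $\xi$ in the image of $H_*^{\BM}(V')$,
\[\kappa\cap\xi=q_*\bigl(\alpha\cap[\Emb_{\fT}(X)]^{\vir}\bigr),\]
where $q=\sum m_i[Y_i]$ and $\alpha$ has compact support in $q^{-1}(V\cap Z)$.
\item If some $Y_i$ has geometric genus $h_i$ and Chern number $c_i$ with $v(h_i,c_i)<0$, then $\kappa\cap\xi=0$.
\end{enumerate}
\end{prop}

\pf
By (A2), choose an irreducible $V'$ over which the support $Y$ and the components $Y_i\subset Y$ extend to flat families. By continuity, at every point of $V'$ the cycle is $\sum m_i[Y_i]$, and $[Y]=\sum[Y_i]$. So all these curves are regular. If there is a component as in (3), number it $Y_1$.

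Curves with $k$ flat closed subschemes form an algebraic stack which is representable and separated over $\fM$. Let $\fT_0$ be the Zariski closure of the image of $V'$ in this stack. Let $\fS_0$ be the Zariski closure of the image of $V'$ in $\fM$ under $Y_1$. Both are irreducible. Functorial resolution of singularities \cite{Temkin} applies to these stacks. It gives resolutions $\fS\to\fS_0$ and $\fT\to\fT_0$ with a compatible map $\fT\to\fS$. After a further modification, $V'$ maps to $\fT$. The conditions in (1) are constructible and hold on a Zariski dense set, so (1) is true.

Let $\cA\subset\cD\times_{\fM}\fT$ be the open set where $Y$ is regular, $q=\sum m_i[Y_i]$ lies in $\cZ$, and the Chern numbers of the $Y_i$ have the same values as on $V'$. By Lemma \ref{smoothness}, $\cA$ is a complex manifold, and its virtual class is $[\cA]$. The map $V'\to\cA$ is proper because $V'\to\cZ$ is proper.

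By Poincar\'e duality on $\cA$, the image of any class in $H_*^{\BM}(V')$ has the form $\alpha\cap[\cA]$, where $\alpha$ is supported on the image of $V'$. Lemma \ref{restriction} gives
\[q^*\kappa\cap(\alpha\cap[\cA])=\alpha\cap[\Emb_{\fT}(X)]^{\vir}.\]
The support of $\alpha$ meets $q^{-1}(Z)$ in a compact set. This proves (2).

For (3), note that a dense open subset of $\fS_0$ parametrizes integral curves of geometric genus $h_1$. Choose a point of $V'$ which maps to this subset. Near the corresponding regular curve $Y_1$, the space $\cD\times_{\fM}\fS_0$ has dimension $b+\dim\fS+\chi(Y_1,T)$ by Lemma \ref{smoothness}. It injects into the Barlet space, so by Lemma \ref{dimension} its dimension is at most $b+v(h_1,c_1)$. Therefore
\[\dim\fS+\chi(Y_1,T)\leq v(h_1,c_1)<0 .\]
Now (3) follows from (2) and Lemma \ref{vanishing}.
\stop

\section{Contributions of smooth curves}

Fix $n,g,h$, an integer $m\geq1$, and an integer $c\geq0$ with $(m-1)c=0$. Assume that $n=3$ or $g=h=0$. Let $C$ be a smooth connected compact curve of genus $h$ and Chern number $c$ in a complex $n$-fold $X_0$. Say that a family with fiber $X_0$ is \emph{good} if all cycles near $mC$ are regular.

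Any family with fiber $X_0$ can be enlarged near $C$ to a good one. Choose coordinates $(x,y)$ at a point of $C$, with $C=\{y=0\}$, and extend them to the family. Let $D=\{x=0\}$, so $d=m$. By (\ref{polar}), finitely many fields with Laurent monomial coefficients in these coordinates span $H^1(V(I_C^{nm^2}),T)$. Reglue by these fields, and apply Lemma \ref{open}.

Consider a good family, and let $\cZ$ be a small neighborhood of $mC$. Each component of a cycle in $\cZ$ is homologous to a positive multiple of $C$, so its Chern number is nonnegative. By Corollary \ref{top}, $p_*[\cM_g]^{\vir}$ is an analytic cycle of dimension $b+v(h,c)$, of the form
\begin{equation}\label{expansion}
p_*[\cM_g]^{\vir}=\sum_Wa_W\,p_*[W].
\end{equation}
Here $W$ runs over irreducible components of the spaces $\cE_{h',j}$ of that dimension. Distinct $W$ have distinct images, so the coefficients are unique.

The space $\cE_{h,m}$ is smooth at $C$, so just one of its components $W_C$ contains $C$. Define
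\[a(\cX/B,C):=a_{W_C}.\]
This number does not change when $\cZ$ is shrunk, or when $C$ is replaced by a nearby curve in $W_C$.

\begin{prop}\label{universal}
The number $a(\cX/B,C)$ depends only on $n,g,h,m$ and $c$.
\end{prop}

\pf
We prove two claims.

\begin{claim}\label{sub}
If $B'\subset B$ is a submanifold over which the family is still good, then $a(\cX/B',C)=a(\cX/B,C)$.
\end{claim}

Apply the Gysin map $i^!$ to (\ref{expansion}). By (A3), the left side becomes the corresponding class over $B'$.

Smoothability does not depend on the family, so the part of $\cE_{h',j}$ over $B'$ is the corresponding space $\cE'_{h',j}$ for $B'$. By Lemma \ref{dense}, this has the expected dimension, and the general point of each of its components $W'$ is a smooth curve. At such a point $\cE_{h',j}$ is smooth. It is also transverse to $B'$, because the curve is regular over $B'$. Therefore each $W'$ lies in exactly one $W$, and
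\[i^![W]=\sum_{W'\subset W}[W'].\]
So $a_{W'}=a_W$ whenever $W'\subset W$. Claim \ref{sub} follows.

\begin{claim}\label{germ}
$a(\cX/B,C)$ depends only on the germ of $X_0$ along $C$.
\end{claim}

Suppose that $B_1$ and $B_2$ are the bases of two good families containing this germ. Choose coordinates and vector fields on $X_0$ as above, and extend them to both families. Regluing gives good families over $B_1\times\Delta$ and $B_2\times\Delta$. Their restrictions to $\Delta$ agree near $C$, and are good. Apply Claim \ref{sub} to each inclusion in
\[B_1\subset B_1\times\Delta\supset\Delta\subset B_2\times\Delta\supset B_2 .\]
This proves Claim \ref{germ}.

\medskip

Now let $C_t\subset X_t$ vary holomorphically. Near any $t_0$, enlarge the family to one which is good for $C_{t_0}$. It is then good for the nearby curves $C_t$, and these lie in $W_{C_{t_0}}$. So $a$ is locally constant in $t$.

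Deformation to the normal cone joins any germ to the germ of the zero section in the total space of its normal bundle $N$. The stack of pairs $(C,N)$ of given genus, rank and degree is smooth and connected. This completes the proof.
\stop

Write $a(n,g,h,m,c)$ for this number, and define
\[A_{h,m}(u):=\sum_ga(3,g,h,m,0)\,u^{2g-2}.\]

\begin{lemma}\label{values}
The series $A_{h,m}$ have the properties stated in Theorem \ref{threefolds}. Moreover,
\[\sum_ga(3,g,h,1,c)\,u^{2g-2}=u^{2h-2}\left(\frac{\sin(u/2)}{u/2}\right)^{2h-2+c},\]
and for all $n\geq3$ we have $a(n,0,0,1,c)=1$ and $a(n,0,0,m,0)=m^{-3}$.
\end{lemma}

\pf
The coefficient $a$ vanishes unless $mC$ is the cycle of a genus $g$ stable map. For $h\geq1$, the Riemann--Hurwitz formula then requires $g-1\geq m(h-1)$. This gives the order of vanishing of $A_{h,m}$.

For the explicit values, we use Proposition \ref{universal} to take $X_0=\Tot(N)$ for a convenient $N$ with $H^1(C,N)=0$. Then $W_C\to B$ is a submersion at $C$. Suppose that $W_C$ is the only $W$ whose image contains $mC$. Restricting (\ref{expansion}) to $X_0$ then shows that $a$ is the usual contribution of degree $m$ covers of the unobstructed curve $C$ to Gromov--Witten invariants. In each case below we check this assumption and quote the contribution.

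\emph{The case $m=1$.} Every cycle near $C$ is a smooth curve in $W_C$. For $n=3$, take $N$ to be a sum of general line bundles of degree at least $h-1$. The contribution is the stated series, by the formula for degenerate contributions in \cite{Pand}. For $g=h=0$ and any $n$, the only stable map onto $C$ is the embedding, so $a=1$.

\emph{The case $h=c=0$.} Take $N=\cO^{n-3}\oplus\cO(-1)^2$. By Section \ref{example}, $C$ is the only smoothable curve supported on $C$, so the assumption holds. The space $\Tot(N)$ is the product of $\mathbb C^{n-3}$ with $\Tot(\cO(-1)^2)$. The contribution is $m^{-3}$ in genus zero. For $n=3$, it is $\frac1m(2\sin\frac{mu}2)^{-2}$ in all genera \cite{FP}.

\medskip

In the two remaining cases $n=3$ and $c=0$, and we use the following claim.

\begin{claim}\label{rigid}
Suppose that $H^1(C,N)=0$, and that $H^0(f^*N)=0$ for every finite map $f$ of degree at most $m$ from a smooth curve to $C$. Let $C_t\subset X_t$ be the unique deformation of $C$. Then every cycle near $mC$ is some $mC_t$.
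\end{claim}

Suppose not. Then there are cycles $z_i\to mC$ in $X_{t_i}$ whose maximal distance $r_i$ from $C_{t_i}$ is positive. Cover $C$ by finitely many charts $(x,y)$ in which $C_t=\{y=0\}$. In the coordinates $(x,y/r_i)$, the transition maps converge to those of $\Tot(N)$, and the $z_i$ are bounded $m$-sheeted covers of the $x$-disc. By Montel's theorem, a subsequence converges to a compact cycle of degree $m$ in $\Tot(N)$ which is not supported on the zero section. Normalizing one of its components gives a nonzero section of some $f^*N$. This contradiction proves Claim \ref{rigid}.

\medskip

\emph{The case $h=1$.} Take $N=L\oplus L^{-1}$, where $L$ has degree zero and is not torsion. The pullback of $L$ under a finite map is not torsion, so Claim \ref{rigid} applies. The contribution is $\sum_{i\mid m}i/m$ in genus one, and zero in higher genus \cite{Pand}.

\emph{The case $h=m=2$.} Take $N$ general of rank two and degree two. Then $N$ is stable. Also $H^*(N\otimes L)=0$ for all $L$ with $L^2\cong\cO$, since this is an open condition which holds for a general sum of line bundles of degree one. A double cover has $f_*\cO=\cO\oplus L^{-1}$, where either $L^2\cong\cO$ or $\deg L\geq1$. In the second case $H^0(N\otimes L^{-1})=0$ by stability. So Claim \ref{rigid} applies.

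The contribution is therefore the integral of $c_{\mathrm{top}}(-R\pi_*f^*N)$ over the space of degree two stable maps to $C$. This is the local invariant of Bryan and Pandharipande with equal torus weights. By the degree two calculation in \cite{BP}, the disconnected series for a curve of genus $h$ is
\[s^{4h-4}\bigl((4-2s)^{h-1}+(4+2s)^{h-1}\bigr).\]
For $h=2$ this is $8s^4$. Subtracting the disconnected part $\frac12A_{2,1}^2$ leaves $\frac{15}2s^4$.
\stop

\section{Comparing the integer counts with Gromov--Witten invariants}

In this section, $\cX\to B$ is the family of Proposition \ref{thickening}, and $c=c_1(X)\cdot\beta$. Fix $g$. By (A4) and Lemma \ref{restriction},
\begin{equation}\label{sum}
\gw_{g,\beta}=\sum_i\kappa\cap\xi_i .
\end{equation}
Only the $V_i$ which meet the compact set $Z$ contribute, and there are finitely many of these.

\medskip

\noindent\emph{Proof of Theorem \ref{decomposition}:}
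Let $\cM^*\subset\cM_g$ be the open set of maps which cover no curve more than once and contract no subcurve of positive arithmetic genus. For such a map $f$ with image $Y$, we have $R^1f_*\cO=0$, and $f_*\cO/\cO_Y$ has finite length. So $f$ is regular.

By Lemma \ref{smoothness}, $\cM^*$ is smooth over the stack of nodal curves, and its virtual class is its fundamental class. So maps with smooth domain are dense in $\cM^*$. By the last statement of Lemma \ref{dimension}, embeddings are dense. Therefore the components of the cone which lie over $\cM^*$ contribute exactly $p_*[\cE_{g,1}]$ to $\sum\xi_i$. By Lemma \ref{restriction}, they contribute $\emb_{g,\beta}$ to (\ref{sum}).

Every other $V_i$ lies in $p(\cM_g\setminus\cM^*)$, so $V_i\cap Z\subset Z^{\mathrm{fac}}$. The general cycle in such a $V_i$ is connected. Either it has a multiple component, or the geometric genera of its components add up to less than $g$. By (A4), we may apply parts (1) and (2) of Proposition \ref{represent} to each of the corresponding $\xi_i$.
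\stop

\noindent\emph{Proof of Theorems \ref{threefolds} and \ref{genus zero}:}
Assume that $c\geq0$, and that either $n=3$, or $g=0$ and $X$ is semipositive. Call $V_i$ \emph{negative} if its general cycle has a component of negative Chern number.

We first show that $\kappa\cap\xi_i=0$ for negative $V_i$. We may assume that $V_i$ meets $Z$. Let the negative component have geometric genus $h_1$ and Chern number $c_1<0$. If $n=3$, then $v(h_1,c_1)=c_1<0$.

If $g=0$, then $h_1=0$. Choose general cycles in $V_i$ which converge to a point of $Z$. A subsequence of the normalizations of the negative component converges to a genus zero stable map to $X$ with Chern number $c_1$. Semipositivity gives $c_1<3-n$, so again $v(h_1,c_1)<0$. In both cases, (A4) and part (3) of Proposition \ref{represent} give $\kappa\cap\xi_i=0$.

Now consider the other $V_i$. The class $\xi_i$ has degree $2(b+v(g,c))$. By Corollary \ref{top}, it is either zero or a multiple of $p_*[W]$, where $W$ is a component of some $\cE_{h,m}$ with $h\leq g$ and $(m-1)c=0$.

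To find the total coefficient of $p_*[W]$, choose a smooth curve $C\in W$. The family is good for $C$. No cycle near $mC$ has a component of negative Chern number, so no negative $V_i$ contains $mC$. Therefore the total coefficient is $a(\cX/B,C)$. By Proposition \ref{universal}, this is $a(n,g,h,m,c)$ for every $W$. Summing over $W$ and using Lemma \ref{restriction}, we obtain
\[\gw_{g,\beta}=\sum_{h\leq g}\ \sum_{\substack{m\beta'=\beta\\(m-1)c=0}}a(n,g,h,m,c)\,m_*\emb_{h,\beta'} .\]
Both theorems now follow from Lemma \ref{values}.
\stop

\noindent\emph{Proof of Corollary \ref{algebraic}:}
If $c<0$, then semipositivity implies that there are no genus zero stable maps of class $\beta$, or that $v(0,c)<0$. In either case the class vanishes.

Otherwise, let $\varepsilon_\beta\in H_*(X^k,\mathbb Q)$ be the class of the integral algebraic cycle used to define $E_{0,\beta}$. A class on $X^k$ is determined by its pairings with products $\gamma_1\times\dotsb\times\gamma_k$. So by Theorem \ref{genus zero}, the image of $[\Mbar_{0,k}(X,\beta)]^{\vir}$ is $\varepsilon_\beta$ if $c>0$, and is $\sum_{m\beta'=\beta}m^{k-3}\varepsilon_{\beta'}$ if $c=0$. For $k\geq3$ these coefficients are integers. The quantum product is given by the correspondences with $k=3$.
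\stop

\section{Generalizations and suggestions for further research}

Nothing in this section is proved here.

\subsection{Symplectic manifolds}

Parker posed his question for all compact symplectic manifolds, and we have answered it only for projective ones. Nonreduced curves have no evident meaning for a nonintegrable almost complex structure. Equation (\ref{closure}) needs only complex structures near each cycle, and may be a better starting point. We do not know whether $E_{g,\beta}$ is a symplectic invariant when $n\geq4$ and $g\geq1$.

\subsection{Higher dimensions}

The classes $\alpha_{\fT}$ in Theorem \ref{decomposition} are constructed using $X$. If they can be chosen universally, the result would be a transformation of the kind that Klemm and Pandharipande \cite{KP} expect in every dimension. For Calabi--Yau manifolds of dimension four and five, we expect $E_{1,\beta}$ to equal the genus one invariants defined in \cite{KP} and \cite{PZ}. In higher dimensions, it is a natural candidate for the genus one Gopakumar--Vafa invariant.

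\subsection{The series $A_{h,m}$}

We have not computed $A_{h,m}$ for $h,m\geq2$, apart from $A_{2,2}$. The method of Lemma \ref{values} cannot work in general. A semistable normal bundle of degree $2h-2>0$ is ample, so it acquires sections on covers of large degree. The value of $A_{h,m}$ should then reflect the higher order terms of a general neighborhood of the curve.

\subsection{Other fields}

Theorem \ref{construction} gives curve counts in positive characteristic, where the stack of stable maps need not be Deligne--Mumford. An algebraic replacement for Proposition \ref{thickening} might extend the comparison theorems to other fields, and lift them from homology to Chow groups.

\end{document}
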